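\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\G}{\Gamma}
\newcommand{\T}{\mathcal{T}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\MF}{\mathcal{MF}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\epsilon}
\newcommand{\mass}{\mathsf{m}}
\newcommand{\PMod}{\operatorname{PMod}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}

\begin{document}

\title{Teichm\"uller lattice points with bounded translation length on
the complex of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Maher showed that the mapping classes with translation length at most
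$B$ on the complex of curves have density zero in Teichm\"uller balls.
We find their exact asymptotics. For a closed surface of genus $g$, the
number in a ball of radius $r$ is asymptotic to a positive multiple of
$r^{g\lfloor B\rfloor}e^{(6g-7)r}$. We prove the corresponding formula
for every non-sporadic surface of finite type, and give upper and lower
bounds which are uniform in $B$.

Subject code: 37E30, 20F65, 30F60.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Sigma$ be an orientable surface of genus $g$ with $b$ punctures,
whose Teichm\"uller space $\T$ has dimension $h=6g-6+2b\ge4$. Let $\G$
be the group of orientation preserving mapping classes, which may
permute the punctures. Athreya, Bufetov, Eskin and Mirzakhani
\cite{abem} proved that the number of points of the lattice $\G y$ in
the Teichm\"uller ball $B_r(x)$ is asymptotic to a multiple of $e^{hr}$.
Write $\tau_\gamma=\lim\frac1n d_{\CC}(c,\gamma^nc)$ for the translation
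length of $\gamma$ on the complex of curves, and set
\[ N_B(r)=\bigl|\{\gamma\in\G : \tau_\gamma\le B,\ \gamma y\in B_r(x)\}\bigr|. \]
Maher \cite{maher} proved that $N_B(r)=o(e^{hr})$ for every $B$. We
determine the asymptotics of $N_B(r)$. Put
\[ \kappa=\begin{cases} g+b & \text{if } g\ge2,\\ b-1 & \text{if } g=1,\\
b-4 & \text{if } g=0,\end{cases}\qquad
k(n)=\begin{cases}\kappa n-\min\{2,b-2\} & \text{if $g=1$, $n$ odd},\\
\kappa n & \text{otherwise}.\end{cases} \]
The function $k$ is strictly increasing on the non-negative integers,
and $n\le k(n)\le\kappa n$.

\begin{theorem}\label{thm:main}
Let $x,y\in\T$, let $B\ge0$, and let $k=k(\lfloor B\rfloor)$. There is a
constant $0<c<\infty$, depending on $\Sigma$, $B$, $x$ and $y$, such
that
\[ N_B(r)\sim c\,r^{k}e^{(h-1)r},\quad\text{as } r\to\infty. \]
If $g\ge2$, then the proportion of these elements with $\tau_\gamma$
exactly equal to $\lfloor B\rfloor$ tends to one.
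\end{theorem}

So the proportion of lattice points with translation length at most $B$
is asymptotic to a multiple of $r^ke^{-r}$. In any bisector of positive
measure, as in \cite[Theorem 1.1]{maher}, it is therefore
$O(r^ke^{-r})$. The constant $c$ is obtained as a limit, and we do not
give a closed formula for it. Our second result allows $B$ to depend on
$r$ in any way.

\begin{theorem}\label{thm:uniform}
There are constants $C$ and $r_0$, depending only on $\Sigma$, $x$ and
$y$, such that for all $B\ge0$ and $r\ge r_0$, with
$k=k(\lfloor B\rfloor)$,
\[ C^{-B-1}\le\frac{N_B(r)}{\bigl(1+\frac r{B+1}\bigr)^{k}e^{(h-1)r}}\le C^{B+1}. \]
\end{theorem}

For example, the growth exponent is $h-1$ whenever $B=o(r)$, and for
$0<\theta\le1$ we have
$\frac1r\log N_{\theta r}(r)=h-1+\kappa\theta\log(1/\theta)+O(\theta)+o(1)$.

Yang \cite{yang} improved Maher's theorem to exponential decay, at an
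unspecified rate. The closest earlier work is that of Dowdall and Masur
\cite{dm}, who showed that the number of reducible elements lies between
multiples of $e^{(h-1)r}$ and $e^{(h-1+\e)r}$, for every $\e>0$. This
gives the exponent of $N_0(r)$. Their bound does not cover pseudo-Anosov
elements, which by Theorem \ref{thm:main} account for almost all of
$N_B(r)$ once $B\ge1$. For genericity with respect to other notions of
size, see Erlandsson, Souto and Tao \cite{est}, Choi \cite{choi}, and
Ding and Yang \cite{dy}.

Section \ref{sec:background} lists the results we use. Section
\ref{sec:translation} relates translation length to the function $k$.
Section \ref{sec:thin} contains counting estimates for thin geodesics,
which give the upper bounds of Section \ref{sec:upper}. In Section
\ref{sec:limit} we study limits of rescaled mapping classes, and we
finish both proofs in Section \ref{sec:asymptotics}.

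\subsection{Outline}

The stabilizer of a curve has roughly $e^{(h-1)r}$ lattice points in
$B_r(x)$. A product of $k+1$ stabilizers should have roughly
$r^ke^{(h-1)r}$, as the distance $r$ may be shared among the factors.
Each factor of a typical product has large projection to every side of
its curve. We show that, up to the action of $\gamma$, at most
$k(\lfloor\tau_\gamma\rfloor)$ such curves fit along the axis of
$\gamma$. The basepoint may split one factor in two, which gives $k+1$
factors.

For the upper bound we cut $[x,\gamma x]$ into steps of a fixed large
length. Steps which make progress neither in the complex of curves, nor
in all sides of some curve, have growth exponent close to $h-2$. Steps
which do make progress either contribute to $\tau_\gamma$, or are
retraced by $[x,\gamma^{-1}x]$. We count the two ends of the geodesic in
both orders and take the geometric mean, which gives the retraced steps
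an exponent less than $h-1$. It follows that most elements are products
of exactly $k+1$ factors. Finally, each factor equidistributes as a
rescaled map of the space of measured foliations, and a partition of
unity removes the ambiguity in the factorization.

The use of product regions and of the weight $G$ to count thin geodesics
step by step is due to Eskin and Mirzakhani \cite{em}. Cancellation
between the two ends of $[x,\gamma x]$ is also central to \cite{yang}
and \cite{dm}. Local to global arguments for subsurface projections go
back to work such as Mangahas \cite{mangahas}, and Baik and Kim
\cite{bk} use the bounded geodesic image theorem to compute translation
lengths. Rescaling mapping classes is in the spirit of the use of
geodesic currents in \cite{est}.

\section{Teichm\"uller space and subsurface projections}\label{sec:background}

In this section we fix notation and state the results we need. Let $S$
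be $\Sigma$ or a non-annular subsurface, with its boundary components
regarded as punctures, and let $h_S=\dim\T(S)$. Subsurfaces are
connected, essential, and not pairs of pants. Curves are simple,
essential and non-peripheral. Two curves \emph{cross} if their
intersection number is positive, and a curve \emph{cuts} a subsurface if
it cannot be isotoped off it.

The \emph{sides} of a curve $\alpha$ are the components of
$S\setminus\alpha$ other than pairs of pants. They satisfy
$\sum h_Y=h_S-2$. A curve in $\Sigma$ has one or two sides, and is
determined by any one of them. We call it \emph{dividing} if it has two.
Every other curve cuts at least one side of $\alpha$, and a curve which
crosses $\alpha$ cuts every side. A \emph{label} is either a curve in
$\Sigma$ or the symbol $\emptyset$, whose only side is $\Sigma$.

We write $d$ for the Teichm\"uller metric and $\ell_z$ for hyperbolic
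length. Wolpert's inequality says that $\ell_z\le e^{2d(z,z')}\ell_{z'}$.
Fix $\e_0$ small enough for the collar lemma and Theorem
\ref{thm:product}, and call $\alpha$ \emph{short} at $z$ if
$\ell_z(\alpha)\le\e_0$. The \emph{$\e$-thick part}, where all curves
have length at least $\e$, is cocompact for the pure mapping class group
$\PMod(S)$. We identify measured foliations with measured laminations,
and call one \emph{filling} if it has positive intersection number with
every curve.

Let $\pi_Y$ be the subsurface projection to the curve graph $\CC(Y)$,
which is the Farey graph if $h_Y=2$. A point of $\T$ is projected using
its shortest markings, and $d_Y(u,v)$ is the diameter of
$\pi_Y(u)\cup\pi_Y(v)$. The \emph{shadow} in $Y$ of a Teichm\"uller
geodesic $[u,v]$ is its image under $\pi_Y$. There is a constant
$K_0\ge10$ for which the following hold. Here $Y$ and $Y'$ are
non-annular, while $W$ may be an annulus.

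\begin{itemize}
\item[(P1)] The graph $\CC(Y)$ is hyperbolic, and $\pi_Y$ is coarsely
Lipschitz on $\T$. Disjoint curves cutting $Y$ have $d_Y\le K_0$, and
$d_Y(\alpha,z)\le K_0$ if $\alpha$ is short at $z$ and cuts $Y$. The
shadow of $[u,v]$ is within Hausdorff distance $K_0$ of any geodesic
from $\pi_Y(u)$ to $\pi_Y(v)$ \cite{mm1,mm2,rafi2}.

\item[(P2)] If $d_Y(u,v)\ge K_0$, then $\partial Y$ is short at some
point of $[u,v]$ \cite{rafi1,rafi2}.

\item[(P3)] If $W\subsetneq Y$, and every vertex of a geodesic in
$\CC(Y)$ cuts $W$, then its projection to $W$ has diameter at most
$K_0$. Where defined, $\pi_W\pi_Y$ and $\pi_W$ agree up to $K_0$
\cite{mm2}.

\item[(P4)] If $\partial Y$ cuts $Y'$ and $\partial Y'$ cuts $Y$, and
$z$ is a point of $\T$ or a curve cutting both, then
$\min\{d_Y(\partial Y',z),d_{Y'}(\partial Y,z)\}\le K_0$ \cite{behrstock}.

\item[(P5)] For fixed points or curves $u$ and $v$, the numbers
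$d_W(u,v)$ are bounded. For each $E$, only finitely many $\gamma$
satisfy $\sup_Wd_W(x,\gamma x)\le E$ \cite{mm2}.

\item[(P6)] For each $M$ there are $D$ and $n$ such that, given two
curves at distance at least $D$ in $\CC(S)$, at most $n$ mapping classes
move both by at most $M$ \cite{bowditch}.

\item[(P7)] Curves converging projectively to a filling foliation
converge to a point of $\partial\CC(S)$, and non-proportional uniquely
ergodic foliations give distinct points. A Teichm\"uller ray with
filling vertical foliation has unbounded shadow in $S$ \cite{klarreich}.
\end{itemize}

For the Farey graph the last two statements are classical. Throughout,
$O(1)$ is a quantity bounded in terms of $\Sigma$ alone.

\begin{theorem}[Minsky \cite{minsky}]\label{thm:product}
On the region where $\alpha$ is short, Fenchel--Nielsen coordinates give
a map $z\mapsto(z_\alpha,(z_Y))$ to $\mathbb H^2\times\prod_Y\T(Y)$
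which changes distances by $O(1)$. Here $Y$ runs over the sides of
$\alpha$, the product has the sup metric, $\mathbb H^2$ has curvature
$-4$, and $\operatorname{Im}z_\alpha=1/\ell_z(\alpha)$.
\end{theorem}

Curves in $Y$ have uniformly comparable lengths at $z$ and at $z_Y$, so
these two points have the same projection to $\CC(Y)$, up to $O(1)$.

Let $Q(o)$ be the sphere of unit area quadratic differentials at
$o\in\T(S)$, with the conditional Masur--Veech measure $s_o$, and let
$q_o(z)\in Q(o)$ point towards $z$. For $s_o$-almost every differential
the vertical foliation is filling and uniquely ergodic \cite{masur}.

\begin{theorem}[\cite{abem}, see {\cite[Theorem 2.1]{maher}}]\label{thm:abem}
Place a mass $e^{-h_St}$ at $(q_o(fo),q_o(f^{-1}o))$ for each
$f\in\PMod(S)$ with $d(o,fo)\le t$. As $t\to\infty$, these measures
converge to a finite non-zero measure which is absolutely continuous
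with respect to $s_o\times s_o$.
\end{theorem}

This is written out in \cite{abem} for closed surfaces. As in
\cite{maher}, we use it for surfaces of finite type. For $h_S=2$ it is a
classical theorem on Fuchsian groups \cite{nicholls}.

\section{Translation length}\label{sec:translation}

The aim of this section is to bound the number of curves along the axis
of $\gamma$ with large projections to all their sides, Proposition
\ref{prop:principal}, and to detect such curves locally, Proposition
\ref{prop:chain}.

Let $c_0,\dots,c_n$ be an edge path in $\CC(\Sigma)$. A finite sequence
of curves is \emph{threaded} on the path if its terms are given
non-decreasing \emph{positions} in $\frac12\Z$ as follows.
\begin{itemize}
\item A term with integer position $p$ equals $c_p$, and is the only
term with this position.
\item A term with position $p+\frac12$ is dividing. One side, the
\emph{back}, contains $c_p$, and the other, the \emph{front}, contains
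$c_{p+1}$. We say that the edge $c_pc_{p+1}$ \emph{carries} the curve.
\item Of two terms with the same position, the earlier lies in the back
of the later, and the later lies in the front of the earlier.
\end{itemize}

\begin{lemma}\label{lem:transport}
Suppose $\alpha_1,\dots,\alpha_m$ is threaded on $c_0,\dots,c_n$, and
$\theta_i\in\G$ preserves $\alpha_i$ and each of its sides. Then
$d_\CC(c_0,\theta_1\cdots\theta_mc_n)\le n$.
\end{lemma}

\begin{proof}
Apply $\theta_m$ to all vertices beyond the position of $\alpha_m$. The
result is a path. The sequence $\alpha_1,\dots,\alpha_{m-1}$ is threaded
on it, because if $\alpha_m$ shares its position with an earlier curve
then its front is contained in the front of that curve. Now use
induction.
\end{proof}

\begin{lemma}\label{lem:thread}
Let $P$ be a finite set of curves which cross both $c$ and $c'$, with
$d_Y(c,c')\ge10K_0$ for all their sides $Y$. Say that a curve
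$v\ne\alpha$ is \emph{before} $\alpha\in P$ if $d_Y(v,c)\le K_0$ for
each side $Y$ of $\alpha$ which $v$ cuts, and define \emph{after} in the
same way using $c'$. Then $P$ can be ordered, and threaded on a geodesic
from $c$ to $c'$, so that earlier terms are before later ones, and later
terms are after earlier ones. A curve carried by an edge crosses every
vertex not on that edge.
\end{lemma}

\begin{proof}
Choose a geodesic $c_0,\dots,c_n$ with as many vertices in $P$ as
possible. Let $\alpha\in P$, and consider the vertices which do not
cross $\alpha$. By (P3), each side is missed by some vertex. So either
$\alpha$ is a vertex, and its two neighbours, which cross, lie in one
side, or $\alpha$ is dividing and both sides contain vertices. Vertices
in different sides are adjacent. In either case we are considering two
or three consecutive vertices. By (P3), all vertices up to and including
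the first of them are before $\alpha$, and all vertices from the last of
them on are after $\alpha$.

If there are three, say $c_{p-1},c_p,c_{p+1}$, then $c_{p-1}$ and
$c_{p+1}$ lie in one side $Y$ and are far apart in $\CC(Y)$. They
therefore fill $Y$, and determine $\alpha$. In particular $c_p$ is not
an element of $P\setminus\{\alpha\}$. We could replace $c_p$ by
$\alpha$, so maximality gives $c_p=\alpha$. If there are two, they span
an edge with its ends in different sides. This defines the positions.

Let $\alpha\ne\alpha'$ be in $P$. Choose a side $Y$ of $\alpha$ cut by
$\alpha'$, and a side $Y'$ of $\alpha'$ cut by $\alpha$, and apply (P4)
to $c$ and to $c'$. Either $d_Y(\alpha',c')$ and $d_{Y'}(\alpha,c)$ are
both at most $K_0$, or this holds with $c$ and $c'$ exchanged. Each of
$Y$ and $Y'$ alone detects which alternative occurs, so it is
independent of the choices. Write $\alpha\prec\alpha'$ in the first
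case, and $\alpha'\prec\alpha$ in the second.

Suppose $\alpha$ has smaller position than $\alpha'$. If either is a
vertex, then $\alpha\prec\alpha'$ by the first paragraph. Otherwise some
vertex $v$ is after $\alpha$ and before $\alpha'$. We may choose the
sides so that $v$ cuts one of them: this is clear if $\alpha$ and
$\alpha'$ cross, and otherwise $Y$ and $Y'$ fill $\Sigma$. By symmetry,
say $v$ cuts $Y$. If $\alpha'\prec\alpha$, then $d_Y(v,\alpha')\ge8K_0$.
So $v$ crosses $\alpha'$ and cuts $Y'$, and $d_{Y'}(v,\alpha)\ge8K_0$,
contrary to (P4). Thus $\alpha\prec\alpha'$.

Finally, suppose $\alpha\prec\alpha'$ both have position $p+\frac12$.
The curve $\alpha'$ is after $\alpha$, and is disjoint from $c_p$, which
is before $\alpha$. So $\alpha'$ cannot cut the back of $\alpha$, and
lies in its front. Similarly $\alpha$ lies in the back of $\alpha'$.
Hence $\prec$ orders the curves with this position by inclusion of their
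backs.
\end{proof}

The \emph{weight} of a complementary component of a separating curve is
its genus plus the number of punctures of $\Sigma$ it contains. Weight
increases under strict inclusion, and a planar side has weight at least
three. So a nested family of dividing curves, whose first back and last
front have weights $w_1$ and $w_2$, has at most
\begin{equation}\label{eq:nested}
g+b+1-w_1-w_2\le\kappa-1
\end{equation}
members. For the inequality, note that one of these two sides is planar
if $g=1$, and both are if $g=0$.

\begin{lemma}\label{lem:realize}
For each $n\ge0$ there is a path $c_0,\dots,c_n$ with $c_n\in\G c_0$,
and a sequence of $k(n)+1$ curves threaded on it, starting at $c_0$ and
ending at $c_n$, whose consecutive terms are distinct and disjoint.
\end{lemma}

\begin{proof}
We use all the vertices, and as many curves as possible on each edge.
Call a curve bounding a twice-punctured disc a pants curve. Take the
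vertices to be non-separating if $g\ge2$, with consecutive ones in
disjoint one-holed tori. Take them to be pants curves if $g=0$, and
alternately non-separating curves and pants curves if $g=1$. Adding one
handle or puncture at a time, we place $\kappa-1$ curves on each edge.
If $g=1$ and $n$ is odd, then one edge must have ends of the same kind.
For $b\le3$ use two non-separating curves, and for $b\ge4$ use two pants
curves, separated by $b-4$ nested curves. This loses $\min\{2,b-2\}$
curves.
\end{proof}

Let $\gamma$ be pseudo-Anosov, with invariant laminations $\lambda^\pm$.
We may assume $K_0$ is such that, for any curve $c$ and proper
subsurface $Y$, we have $d_Y(\gamma^{\pm j}c,\lambda^\pm)\le K_0$ for
all large $j$. Call a curve \emph{principal} for $\gamma$ if
$d_Y(\lambda^-,\lambda^+)\ge20K_0$ for each of its sides. For distinct
principal curves write $\alpha\prec\alpha'$ if
$d_Y(\alpha',\lambda^+)\le2K_0$ for each side $Y$ of $\alpha$ cut by
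$\alpha'$. Lemma \ref{lem:thread}, applied to $\gamma^{-j}c$ and
$\gamma^jc$, shows that this is a total order. It is invariant under
$\gamma$, and $\gamma^{-j}\alpha'\prec\alpha\prec\gamma^j\alpha'$ for
all large $j$.

\begin{proposition}\label{prop:principal}
If $\gamma$ has $m\ge1$ distinct orbits of principal curves, then
$m\le k(\lfloor\tau_\gamma\rfloor)$. Moreover, either $\tau_\gamma$ is
an integer or $m\le\tau_\gamma$.
\end{proposition}

\begin{proof}
Write $\tau=\tau_\gamma$. List the curves in these orbits in increasing
order as $\beta_i$, so that $\gamma\beta_i=\beta_{i+m}$. By Lemma
\ref{lem:thread}, there is an $L$ such that for every $N$ the sequence
$\beta_0,\dots,\beta_{Nm}$ is threaded on a geodesic from $\gamma^{-L}c$
to $\gamma^{N+L}c$. This has length $\tau N+o(N)$, so \eqref{eq:nested}
gives $m\le\kappa\tau$. There are three cases.

\emph{Case 1: some curve, say $\beta_0$, is not dividing.} Its
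translates are vertices of the geodesic, in order, so
$\tau=d_\CC(\beta_0,\gamma\beta_0)$ is an integer.

\emph{Case 2: all are dividing, and two consecutive ones, say $\beta_0$
and $\beta_1$, are disjoint.} Let $A_0$ be the side of $\beta_0$ not
containing $\beta_1$, and define $A_1$ symmetrically. Let $V_i$ consist
of $\beta_i$ and the curves in $A_i$. Every curve of $V_0$ is adjacent
to every curve of $V_1$, so $\tau\le1+\min d_\CC(V_1,\gamma V_0)$.

The geodesic has a vertex in $\gamma^jV_0$, namely $\gamma^j\beta_0$ or
an end of the edge carrying it, and likewise a vertex in $\gamma^jV_1$.
They span an edge $e_j$. By Lemma \ref{lem:thread}, $\gamma^j\beta_0$ is
the initial vertex of $e_j$ or is carried by it, and $\gamma^j\beta_1$
is its terminal vertex or is carried by it. So the edges $e_j$ run from
$\gamma^jV_0$ to $\gamma^jV_1$ and occur in order. They are distinct: if
$e_j=e_{j+1}$, then this edge carries $\gamma^{j+1}\beta_0$, whose back
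$\gamma^{j+1}A_0$ then strictly contains $\gamma^jA_0$, although the two
have equal weight. Therefore $\tau=1+\min d_\CC(V_1,\gamma V_0)$ is an
integer.

\emph{Case 3: consecutive curves always cross.} Their positions then
differ by at least one, so $m\le\tau$, and
$m\le\lfloor\tau\rfloor\le k(\lfloor\tau\rfloor)$.

This finishes the proof, except in Cases 1 and 2 when $g=1$, $b\ge3$ and
$\tau=n$ is odd. Then each separating curve bounds a unique punctured
disc, and an edge carries at most $b-2$ curves.

In Case 1, some edge between $\beta_0$ and $\gamma\beta_0$ has both ends
separating, or both non-separating. If they are non-separating, it
carries no curves. If they bound disjoint discs, it carries at most
$\max\{0,b-4\}$, by \eqref{eq:nested}. Otherwise one end lies in the
disc bounded by the other end $v$. Then $v$ is dividing, so it is
strictly between $\beta_0$ and $\gamma\beta_0$, and both its neighbours
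lie in its disc. On both edges at $v$ the weights in \eqref{eq:nested}
are at least $2$ and $3$, so each carries at most $b-3$ curves. In every
case $m\le\kappa n-\min\{2,b-2\}$.

In Case 2, the curves with positions in a closed interval $[p,p+1]$ are
dividing and nested, so there are at most $b-2$ of them. Thus
$m\le(b-2)n$. This suffices unless $n=1$, $b\ge4$ and $m=b-2$. In that
situation all but $o(N)$ edges carry $m$ curves, since a curve at a
vertex is counted in two closed intervals. Take two consecutive such
edges. On each of them $\{w_1,w_2\}=\{1,3\}$, the end in the side of
weight one is non-separating, and the other end is separating. So the
first curve on one edge bounds a disc with $b$ punctures, and the first
curve on the other bounds a disc with three. But these two curves differ
by $\gamma$, a contradiction.
\end{proof}

We now turn to the local criterion. When $Y$ is understood, we write
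$(u|v)_z$ for the Gromov product with respect to $d_Y$. Set
\[ \Delta_Y(u',u,v,v')=d_Y(u,v)-(u'|v)_u-(u|v')_v. \]
By (P1), the shadows of $[u',u]$ and $[v,v']$ are at least
$\Delta_Y(u',u,v,v')-O(1)$ apart. Let $K$ be a sufficiently large
constant, depending only on $\Sigma$. A \emph{chain} is a sequence
$(z_i)_{i\in\Z}$ in $\T$, with a label $\alpha_i$ for each \emph{link}
$[z_i,z_{i+1}]$, such that
\[ \Delta_Y(i):=\Delta_Y(z_{i-1},z_i,z_{i+1},z_{i+2})\ge K \]
for each side $Y$ of $\alpha_i$. If $\alpha_i$ is a curve, then it is
short somewhere on its link, by (P2).

\begin{lemma}\label{lem:local}
In a chain, let $j,j'\le i<l,l'$. In each side $Y$ of $\alpha_i$,
\[ (z_i|z_l)_{z_{i+1}}\le(z_i|z_{i+2})_{z_{i+1}}+O(1),\qquad
(z_j|z_{i+1})_{z_i}\le(z_{i-1}|z_{i+1})_{z_i}+O(1), \]
and the shadows of $[z_j,z_{j'}]$ and $[z_l,z_{l'}]$ are at least
$\Delta_Y(i)-O(1)$ apart.
\end{lemma}

\begin{proof}
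The last assertion follows from the two inequalities and thin triangles.
By symmetry it is enough to prove the first inequality, with some error
$C_1$, which we do by induction on $l-i$. It is clear for $l\le i+2$.
For larger $l$, the inductive hypothesis gives
\begin{equation}\label{eq:induct}
\Delta_{Y'}(z_i,z_{i+1},z_{i+2},z_l)\ge K-C_1
\end{equation}
for each side $Y'$ of $\alpha_{i+1}$.

If $\alpha_i=\alpha_{i+1}$, then \eqref{eq:induct} says that
$(z_{i+2}|z_l)_{z_{i+1}}\ge(z_i|z_{i+2})_{z_{i+1}}+K-C_1$, and the
inequality follows from hyperbolicity.

If $\alpha_i$ is a curve other than $\alpha_{i+1}$, then it cuts some
$Y'$, and projects near the shadow of $[z_i,z_{i+1}]$. By
\eqref{eq:induct} it is nowhere short on $[z_{i+2},z_l]$. So
$d_Y(z_{i+2},z_l)<K_0$, and the inequality follows.

If $\alpha_i=\emptyset$ and $\alpha_{i+1}$ is a curve, then by
\eqref{eq:induct} this curve is short somewhere on each of the four
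geodesics from $\{z_i,z_{i+1}\}$ to $\{z_{i+2},z_l\}$. Both Gromov
products in $\CC(\Sigma)$ then equal
$(z_i|\alpha_{i+1})_{z_{i+1}}+O(1)$.

Once $K-C_1$ is large, the error in each case is independent of $K$ and
$C_1$. So we may choose $C_1$ first, and then $K$.
\end{proof}

A chain is \emph{$\gamma$-periodic} if $\gamma z_i=z_{i+p}$ and
$\gamma\alpha_i=\alpha_{i+p}$ for some $p\ge1$ and all $i$. A
\emph{period} is a set of $p$ consecutive links.

\begin{proposition}\label{prop:chain}
In a $\gamma$-periodic chain, at most $\tau_\gamma$ links in a period
are labelled $\emptyset$. If the labels are not all equal, then $\gamma$
is pseudo-Anosov, and the curves among them are principal and occur in
non-decreasing order. In any case, a period contains at most
$k(\lfloor\tau_\gamma\rfloor)+1$ distinct curves.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:local} and thin quadrilaterals, the shadow of
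$[z_0,\gamma^Nz_0]$ in $\Sigma$ passes within $O(1)$ of the shadow of
each intervening link labelled $\emptyset$. Two such links with a third
between them have shadows at least $K-O(1)$ apart. This gives the first
assertion.

Suppose $i<j<l$ and $\alpha_i=\alpha_l$ is a curve. Then
$\alpha_j=\alpha_i$. Otherwise $\alpha_i$ would cut a side of
$\alpha_j$, and project near the shadows of both link $i$ and link $l$,
contrary to Lemma \ref{lem:local}. So if the labels are not all equal,
some label is a curve $\alpha$ with infinite $\gamma$-orbit.

Suppose then that a power of $\gamma$ fixes a curve $c$. This curve cuts
a side $Y$ of $\alpha$. Choose $z$ at which $c$ is short. Only finitely
many curves are short somewhere on $[z,z_0]$. So by (P2), if
$\gamma^jc=c$ and $|j|$ is large, then
$d_Y(c,\gamma^jz_0)=d_{\gamma^{-j}Y}(c,z_0)=O(1)$. This contradicts the
bound $d_Y(\gamma^{-j}z_0,\gamma^jz_0)\ge K-O(1)$ from Lemma
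\ref{lem:local}. Hence $\gamma$ is pseudo-Anosov, and the same bound
shows that all the curves are principal. A different curve labelling a
later link projects far from $\lambda^-$ in the sides of $\alpha_i$
which it cuts, which gives the order.

If $\alpha$ is the first curve in a period, then all the curves in that
period lie between $\alpha$ and $\gamma\alpha$ inclusive. The last
assertion now follows from Proposition \ref{prop:principal}.
\end{proof}

\section{Thin geodesics}\label{sec:thin}

In this section we count endpoints of geodesics whose shadows are
constrained. Following \cite{em}, for $z\in\T(S)$ let
\[ G(z)=\prod_{\alpha\text{ short at }z}\bigl(\e_0/\ell_z(\alpha)\bigr)^{1/2}\ge1. \]
By Wolpert's inequality, $\log G$ is Lipschitz. The \emph{mass} of a
subset of $\T(S)$ is the infimum of $\sum G(z_i)$ over its covers by
unit balls $B_1(z_i)$.

A ball of radius $R$ is covered by a number of unit balls depending only
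on $R$ and $S$. Indeed, by Royden's theorem and the Bers embedding,
balls of a definite radius are uniformly bi-Lipschitz to subsets of
normed spaces of dimension $h_S$. By Theorem \ref{thm:abem} and
cocompactness,
\begin{equation}\label{eq:thick}
\text{if $z$ is $\e$-thick, the $\e$-thick part of $B_t(z)$ has mass at most } C_\e e^{h_St}.
\end{equation}
We also use the standard estimate (see \cite[Section 2]{em})
\begin{equation}\label{eq:mult}
|\{\gamma\in\G: d(z,\gamma z')\le R\}|\le C_R\,G(z)G(z').
\end{equation}
To see this, note that a Bers pants decomposition for $z'$ has boundedly
many possible images. Up to boundedly many choices, $\gamma$ is then
determined by a multitwist about it, and Minsky's product regions allow
at most $C_R/\ell_{z'}(\alpha)$ twists about each curve $\alpha$. This
gives a bound $C_RG(z')^2$, and $G(z)$ is comparable to $G(z')$ if the
set is non-empty.

Let $\F$ be a family of oriented geodesic segments. Let $\mass_\F(t)$ be
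the least number such that, for every $z$, the terminal points of the
members of $\F$ of length at most $t$ starting in $B_1(z)$ have mass at
most $\mass_\F(t)G(z)$. Thus following such segments from any set
multiplies its mass by at most $\mass_\F(t)$, and these factors multiply
under concatenation. We say $\F$ has \emph{exponent at most $a$} if
$\mass_\F(t)\le C_\e e^{(a+\e)t}$ for every $\e>0$.

A segment is \emph{thin} if some curve is short along all of it. A
segment of length at most $T$ which is not thin lies in the
$\e_0e^{-2T}$-thick part.

In the coordinates of Theorem \ref{thm:product}, $G(z)$ is comparable to
$(\operatorname{Im}z_\alpha)^{1/2}\prod G(z_Y)$, so masses may be
estimated one factor at a time. In $\mathbb H^2$, start at a point with
imaginary part $e^{2u}$, and consider the points within distance $t$
with imaginary part in $[e^{2v},e^{2v+2}]$. There are none unless
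$|u-v|\le t+1$. Their real parts lie in an interval of length
$O(e^{t+u+v})$, so they are covered by $O(e^{t+u-v})$ unit balls, each
of weight $O(e^v)$. Therefore
\begin{equation}\label{eq:plane}
\text{the factor $\mathbb H^2$ contributes $O(e^t)$ for each $v\in\Z$, and $O((t+1)e^t)$ in all.}
\end{equation}

\begin{lemma}\label{lem:time}
Given $M$ and $\e,\theta>0$, there is a $C$ such that a segment of
length $t$, whose shadow in $S$ has diameter at most $M$, spends time at
most $\theta t+C$ in the $\e$-thick part.
\end{lemma}

\begin{proof}
Otherwise, take a sequence of counterexamples with lengths tending to
infinity. A weak limit of their normalized length measures is a non-zero
finite flow-invariant measure on the moduli space of unit area quadratic
differentials. By Poincar\'e recurrence its support contains a recurrent
point. The vertical foliation of this point is filling, as a curve with
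zero intersection number would have flat length tending to zero. By
(P7), its ray has unbounded shadow. Every initial segment of the ray is
a limit of translates of subsegments of our segments, which contradicts
(P1).
\end{proof}

\begin{lemma}\label{lem:bootstrap}
Suppose $\F$ is closed under taking subsegments, and its members have
shadows in $S$ of diameter at most $M$. If the thin members have
exponent at most $a$, where $a\ge0$, then so does $\F$. The constants
depend only on $S$, $M$ and the constants for the thin members.
\end{lemma}

\begin{proof}
Choose $T$ so that $2\le e^{\e T}$, and thin members of length at most
$T$ multiply mass by at most $e^{(a+\e)T}$. Cut a member of length at
most $t$ into steps of length $T$, the last possibly shorter. By Lemma
\ref{lem:time}, at most $\theta t+C$ steps are not thin, and each of
these multiplies mass by at most a constant $C_T$. There are
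$O(2^{t/T})$ sequences of thin and non-thin steps. Choosing $\theta$
with $C_T^\theta\le e^\e$ gives $\mass_\F(t)\le C'e^{(a+3\e)t}$.
\end{proof}

\begin{lemma}\label{lem:acyl}
For each $M$ there is a $D\ge M$ with the following property. Let $\ell$
be a geodesic in $\CC(S)$. Consider the segments of length at most $T$
whose shadows in $S$ have diameter greater than $D$, and lie within $M$
of $\ell$. Their endpoints in any ball of radius $t$ have mass at most
$C(t+1)$, where $C$ depends only on $S$, $M$ and $T$.
\end{lemma}

\begin{proof}
If $D$ is large, such a segment is not thin. So it lies within bounded
distance of $fo$ for some $f\in\PMod(S)$, where $o$ is a fixed
basepoint. Choose curves $c$ and $c'$ in the projections of its ends.
There are boundedly many possibilities for $f^{-1}(c,c')$. By (P1),
there are at most $C(t+1)$ possibilities for a pair of vertices of
$\ell$ within $M$ of $c$ and $c'$. Once both pairs are chosen, (P6)
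leaves boundedly many choices for $f$.
\end{proof}

\begin{proposition}\label{prop:exponent}
Fix $M$. The following bounds hold, with constants independent of the
geodesics $\ell$ and $\ell_Y$.
\begin{enumerate}
\item The family of all segments in $\T(S)$ has exponent at most $h_S$.
\item The segments whose shadows in $S$ have diameter at most $M$, or
lie within $M$ of a given geodesic $\ell$, have exponent at most
$h_S-1$.
\item Choose a geodesic $\ell_Y\subset\CC(Y)$ for each side $Y$ of each
curve in $\Sigma$. Consider the segments in $\T$ whose shadows in
$\Sigma$ have diameter at most $M$, and for which every curve has a side
$Y$ in which the shadow has diameter at most $M$, or lies within $M$ of
$\ell_Y$. They have exponent at most $h-2$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) We use induction on $h_S$. Boundedly many curves are short somewhere
in a unit ball. So Theorem \ref{thm:product}, \eqref{eq:plane} and the
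inductive hypothesis show that thin segments have exponent at most
$1+\sum h_Y=h_S-1$. Choose $T$ so that thin steps of length at most $T$
multiply mass by at most $e^{h_ST}$. Every segment consists of a
sequence of thin steps, then a segment with $\e_0e^{-2T}$-thick
endpoints, and then another sequence of thin steps, any of which may be
absent. By \eqref{eq:thick}, segments of length at most $t$ multiply
mass by at most $C(t+1)^2e^{h_St}$.

(2) For shadows of bounded diameter, apply Lemma \ref{lem:bootstrap} to
the bound just obtained for thin segments. For shadows near $\ell$, take
$D$ from Lemma \ref{lem:acyl}. Choose $T$ so that steps of length at
most $T$, with shadows of diameter at most $D$, multiply mass by at most
$e^{(h_S-1+\e)T}$. Cut the segment into steps of length $T$. By Lemma
\ref{lem:acyl}, the possible endpoints of the last step whose shadow has
diameter greater than $D$ have mass at most $C(t+1)$. Apply the bound
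for a single step to each of the remaining steps.

(3) For a thin member, apply Theorem \ref{thm:product}, using (2) in the
distinguished side, with $M+O(1)$ in place of $M$, and (1) in any other
side. Together with \eqref{eq:plane}, this gives exponent at most $h-2$
for the thin members. Now apply Lemma \ref{lem:bootstrap}.
\end{proof}

\section{Upper bounds}\label{sec:upper}

Write $|\gamma|=d(x,\gamma x)$. We now prove the upper bound in Theorem
\ref{thm:uniform}, and describe the elements which dominate the count.
Changing $y$ changes distances by a bounded amount, so in Theorem
\ref{thm:uniform} we may assume that $y=x$.

\begin{proposition}\label{prop:upper}
The upper bound in Theorem \ref{thm:uniform} holds. Furthermore, fix $B$
and $\eta>0$, and let $k=k(\lfloor B\rfloor)$. There is an $R$ such
that, for all large $r$, all but $\eta r^ke^{(h-1)r}$ of the elements
with $\tau_\gamma\le B$ and $|\gamma|\le r$ can be written as
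\[ \gamma=f_0\cdots f_k,\qquad \sum|f_i|\le r+R,\qquad f_i\beta_i^-=\beta_i^+, \]
where the $\beta_i^\pm$ are curves of length at most $R$ at $x$, and
$\beta_{i-1}^-\ne\beta_i^+$ for $1\le i\le k$.
\end{proposition}

\begin{proof}
Choose $M$ much larger than $K$. Take $D$ from Lemma \ref{lem:acyl},
applied to $2M$. Then choose $T$ so that $10\le e^{T/16}$, and so that
the three families in Proposition \ref{prop:exponent}, for $S=\Sigma$
and the constant $D$, have $\mass_\F(T)$ at most
\begin{equation}\label{eq:steps}
e^{(h+1/4)T},\qquad e^{(h-3/4)T},\qquad e^{(h-7/4)T}
\end{equation}
respectively. Constants $C$ below depend only on $\Sigma$ and $x$.

Let $\tau_\gamma\le B$. Cut $[x,\gamma x]$ at points
$x=x_0,\dots,x_N=\gamma x$ into $N=\lfloor|\gamma|/T\rfloor+1$ equal
steps $\sigma_i=[x_{i-1},x_i]$. We consider two families of segments
starting at $x$,
\[ X_i=[x,x_i],\qquad X_i'=[x,\gamma^{-1}x_i]. \]
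The second consists of the steps
$\gamma^{-1}\sigma_N,\dots,\gamma^{-1}\sigma_{i+1}$, reversed, so it
shrinks as $i$ grows.

For a label $\alpha$, a step is \emph{$\alpha$-fast} if its shadow in
each side of $\alpha$ has diameter greater than $D$. A step
\emph{escapes} from a segment $X$ if, for some label $\alpha$, it is
$\alpha$-fast, and in each side of $\alpha$ its shadow leaves the
$M$-neighbourhood of the shadow of $X$.

Let $a$ be the least index such that one of $\sigma_1,\dots,\sigma_a$
escapes from $X_a'$, or $a=N$ if there is none. Let $a'$ be the greatest
index larger than $a$ such that $\gamma^{-1}\sigma_{a'}$ escapes from
$X_a$, or $a'=a$ if there is none. Then
\begin{equation}\label{eq:noescape}
\begin{gathered}
\sigma_i\text{ does not escape from }X'_{a-1}\text{ for } i<a,\\
\gamma^{-1}\sigma_i\text{ does not escape from }X_a\text{ for } i>a'.
\end{gathered}
\end{equation}
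The steps $\sigma_i$ with $a<i<a'$ are the \emph{middle} steps.

\begin{claim}\label{claim:middle}
Choose some middle steps, and for each a label for which it is fast. At
most $B$ of these labels are $\emptyset$, and they include at most $k+1$
distinct curves.
\end{claim}

\begin{proof}
Let the chosen indices be $i_1<\dots<i_q$. Cut $[x,\gamma x]$ into links
at $x_a,x_{i_1},\dots,x_{i_q}$. Give the inner links the chosen labels.
The first link is $X_a$, and contains a step escaping from $X_a'$. The
last link contains $\sigma_{a'}$, which escapes from $\gamma X_a$. Give
these two links the labels witnessing the escapes, and extend
$\gamma$-periodically. By Proposition \ref{prop:chain}, it suffices to
show that this is a chain.

Gromov products at the cut points inside $[x,\gamma x]$ are $O(1)$, so
the inner links have $\Delta_Y\ge D-O(1)$. The first link is preceded by
the reverse of $X'_{i_q}\subset X'_a$. So $\Delta_Y(0)$ is, up to
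$O(1)$, the distance from $\pi_Y(x_a)$ to the shadow of $X'_{i_q}$. This
shadow is quasiconvex and contains $\pi_Y(x)$, and some point of
$[x,x_a]$ projects more than $M$ from it. Hence
$\Delta_Y(0)\ge M-O(1)\ge K$. The last link is symmetric.
\end{proof}

We group the middle steps as follows. Take the first which is
$\alpha$-fast for some curve $\alpha$, and form a \emph{block} running
from it to the last $\alpha$-fast middle step. Repeat with the middle
steps after this block. The blocks have distinct curves, so by Claim
\ref{claim:middle} there are $j\le k+1$ of them. Of the remaining middle
steps, at most $B$ are $\emptyset$-fast. The others are not fast for any
label, and we call them \emph{slow}. Let $s$ be the number of all steps
of $[x,\gamma x]$ outside the blocks.

If $\alpha$ is a curve, then on an $\alpha$-fast step $\alpha$ is short
somewhere, by (P2). Every other curve has length at least $\e_0e^{-2T}$
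throughout, for otherwise it would be short along the whole step, and
would bound the shadow in a side of $\alpha$. Define the \emph{height}
of a block to be $\lfloor\log G\rfloor$ at its end nearer to $x$. The
curve of a block has length bounded below at the end of the previous
block, or at $x$ for the first block. So by Wolpert's inequality,
\begin{equation}\label{eq:heights}
\text{the sum of the heights is at most } sT+Cj.
\end{equation}

\begin{claim}\label{claim:block}
Blocks of $n$ steps and a given height, traversed backwards and
translated by $\G$, multiply mass by at most $Ce^{(h-1)nT}$.
\end{claim}

\begin{proof}
Given a unit ball containing the starting point, there are boundedly
many choices for the curve $\alpha$. Move each end by at most $T$ to a
point where $\alpha$ is short, and apply Theorem \ref{thm:product}. In
each side $Y$ both ends are uniformly thick, so this factor contributes
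$Ce^{h_YnT}$ by \eqref{eq:thick}. The height determines the terminal
length of $\alpha$ up to a bounded factor, so $\mathbb H^2$ contributes
$Ce^{nT}$ by \eqref{eq:plane}.
\end{proof}

Divide the steps before $\sigma_a$ into the first $n_0$, ending with the
last $\emptyset$-fast one, and the remaining $n_1$. Here $n_0=0$ if none
is $\emptyset$-fast. Reading backwards from $\gamma x$, divide the steps
after $\sigma_{a'}$ in the same way into $n_0'$ and $n_1'$ steps. Let
$n_2$ be the number of slow steps. The \emph{pattern} of $\gamma$
records $N,a,a',n_0,n_0'$, the division of the middle steps into blocks,
$\emptyset$-fast steps and slow steps, and the heights of the blocks.

\begin{claim}\label{claim:pattern}
At most $C^{B+1}e^{(h-1)NT-sT/4}$ elements have a given pattern.
\end{claim}

\begin{proof}
Let $p=x_a$ and $p'=\gamma^{-1}x_{a-1}$, so $d(p,\gamma p')\le T$. By
\eqref{eq:mult}, it suffices to cover the possible pairs $(p,p')$ by
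products $B_1(z)\times B_1(z')$, and to bound $\sum G(z)G(z')$.

By \eqref{eq:steps}, the possible points $p$ have mass at most
$CP(n_0,n_1)$, where
\[ P(n_0,n_1)=e^{((h+1/4)n_0+(h-3/4)n_1)T}. \]
Suppose instead that we are given a unit ball $B_1(z')$ containing $p'$.
Each shadow of $X'_{a-1}$ is then within $O(1)$ of a known geodesic
$\ell_Y$, from $\pi_Y(x)$ to $\pi_Y(z')$. By \eqref{eq:noescape}, Lemma
\ref{lem:acyl} applies to $\sigma_{n_0}$ if $n_0>0$, so the possible
points $x_{n_0}$ have mass at most $C(n_0+1)$. Also by
\eqref{eq:noescape}, the next $n_1$ steps belong to the third family of
Proposition \ref{prop:exponent}. So the possible points $p$ now have
mass at most $CP^*(n_0,n_1)$, where
\[ P^*(n_0,n_1)=e^{(n_0/4+(h-7/4)n_1)T}. \]
The same two estimates hold for $p'$, with $n_0'$ and $n_1'$, except
that we must also traverse the middle steps. By \eqref{eq:steps} and
Claims \ref{claim:middle} and \ref{claim:block}, these contribute
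\[ J=C^{B+1}e^{((h-7/4)n_2+(h-1)(N-s))T}. \]
Choosing $p$ first, or choosing $p'$ first, we bound the number of
elements by each of
\[ CJ\,P(n_0,n_1)P^*(n_0',n_1')\quad\text{and}\quad CJ\,P^*(n_0,n_1)P(n_0',n_1'). \]
It is therefore bounded by their geometric mean, which is
\[ CJ\,e^{((h/2+1/4)(n_0+n_0')+(h-5/4)(n_1+n_1'))T}. \]
As $h\ge4$, we have $h/2+1/4\le h-5/4$, and the claim follows.
\end{proof}

Now fix $N$, $s$ and $j$. A pattern is determined by a word of length
$s+j$ in at most ten symbols, together with the lengths and heights of
the blocks. There are at most $\binom N{j-1}$ choices for the lengths,
where we read this as one if $j=0$. By \eqref{eq:heights}, there are at
most $e^{(sT+Cj)/8}(1-e^{-1/8})^{-j}$ choices for the heights. Since
$10\le e^{T/16}$ and $j\le\kappa B+1$, the number of elements with these
values of $N$, $s$ and $j$ is at most
\begin{equation}\label{eq:total}
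C^{B+1}\binom N{j-1}e^{(h-1)NT}e^{-sT/16}.
\end{equation}
Sum over $s\ge0$, $j\le k+1$ and $N\le r/T+1$. As
$\lfloor B\rfloor\le k\le\kappa B$, we have
\[ \sum_{i\le k}\binom Ni\le\binom{N+k}k\le C^{B+1}\Bigl(1+\frac r{B+1}\Bigr)^k, \]
and the upper bound follows.

For fixed $B$, the elements with $j\le k$ contribute
$o(r^ke^{(h-1)r})$ by \eqref{eq:total}, using $s=N$ when $j=0$. Those
with $s>s_0$ contribute at most $\frac12\eta r^ke^{(h-1)r}$ if $s_0$ is
large. Any other element has $k+1$ blocks, with curves
$\alpha_0,\dots,\alpha_k$, and its gaps and heights are bounded in terms
of $s_0$. So for $1\le i\le k$ there is a $p_i\in\G$ with $p_ix$ at
bounded distance from the end of block $i-1$ and the start of block $i$.
Put $p_0=1$ and $p_{k+1}=\gamma$. Then $f_i=p_i^{-1}p_{i+1}$,
$\beta_i^+=p_i^{-1}\alpha_i$ and $\beta_i^-=p_{i+1}^{-1}\alpha_i$ have
the required properties.
\end{proof}

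\section{Limit maps}\label{sec:limit}

We now show that the factors $f_i$ equidistribute, Proposition
\ref{prop:equi}, and that typical factorizations are nearly unique,
Proposition \ref{prop:good}.

For $\lambda\in\MF$, let $\|\lambda\|_z$ be the square root of its
extremal length at $z$. For a continuous map $A\colon\MF\to\MF$ which is
homogeneous of degree one, let
$\|A\|=\sup\|A\lambda\|_x/\|\lambda\|_x$. Kerckhoff's formula
\cite{kerckhoff} says that
\begin{equation}\label{eq:kerckhoff}
e^{d(x,fy)}=\sup_{\lambda\ne0}\|f\lambda\|_x/\|\lambda\|_y,
\end{equation}
and so $\|f\|=\|f^{-1}\|=e^{|f|}$. Let $\PP$ be the closure of
$\{f/\|f\|:f\in\G\}$ under locally uniform convergence. This space is
compact and metrizable. Indeed, intersection numbers with finitely many
curves $c$ embed $\MF$ as a closed cone in a Euclidean space, and
$i(f\lambda/\|f\|,c)=i(\lambda,f^{-1}c/\|f\|)$, where $f^{-1}c/\|f\|$
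stays in a compact set.

A \emph{letter} is an element $f\in\G$ together with curves $\beta^\pm$
such that $f\beta^-=\beta^+$. Its \emph{type} consists of $\beta^-$,
$\beta^+$ and the induced bijection $Y_j^-\mapsto Y_j^+$ of their sides.
Let $\LL$ be the disjoint union of one copy of $\PP$ for each type. A
letter determines the point $f/\|f\|$ in the copy for its type. A point
$A\in\LL$ is \emph{regular} if
\begin{equation}\label{eq:regular}
A\lambda=s_0\,i(\lambda,\beta^-)\,\beta^++\sum_js_j\,i(\lambda,F_j^-)\,F_j^+,
\end{equation}
where $s_0\ge0$, the other $s_j$ are positive, and
$F_j^\pm\in\MF(Y_j^\pm)$ is uniquely ergodic and fills $Y_j^\pm$.

\begin{proposition}\label{prop:equi}
Fix a type, and place a mass $e^{-(h-1)t}$ at $f/\|f\|$ for each letter
of this type with $|f|\le t$. As $t\to\infty$, these measures converge
to a finite non-zero measure $\rho$, for which almost every point is
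regular. For all $j$ and $j'$, the joint distribution of the projective
classes of $F_j^-$ and $F_{j'}^+$ is absolutely continuous with respect
to a product of non-atomic measures.
\end{proposition}

\begin{proof}
Let $\beta=\beta^+$ have sides $Y_j$, and let $H$ be the group of pure
mapping classes fixing $\beta$ with its orientation. There is an exact
sequence \cite[Chapter 3]{fm}
\[ 1\to\langle T_\beta\rangle\to H\to\prod_j\PMod(Y_j)\to1, \]
where $T_\beta$ is the Dehn twist. Fix $o_j\in\T(Y_j)$. For $f\in H$,
let $t_j=d(o_j,fo_j)$ and $q_j^\pm=q_{o_j}(f^{\pm1}o_j)$. Let $F_j^\pm$
and $E_j^\pm$ be the vertical and horizontal foliations of $q_j^\pm$,
regarded as elements of $\MF$. When $t_j>0$ we have
$f^{-1}F_j^+=e^{-t_j}E_j^-$ and $f^{-1}E_j^+=e^{t_j}F_j^-$, so for all
$\lambda\in\MF$,
\begin{equation}\label{eq:flow}
i(f\lambda,F_j^+)=e^{-t_j}i(\lambda,E_j^-),\qquad
i(f\lambda,E_j^+)=e^{t_j}i(\lambda,F_j^-).
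\end{equation}

Choose Dehn--Thurston coordinates \cite{ph} for a pants decomposition
containing $\beta$, and let $\operatorname{tw}$ be the twist coordinate
at $\beta$. Its absolute value is continuous and homogeneous on $\MF$,
and equals the weight of $\beta$ on foliations with
$i(\lambda,\beta)=0$. Fix a curve $c$ crossing $\beta$, and set
$n(f)=\operatorname{tw}(fc)/i(c,\beta)$, so that $n(T_\beta f)=n(f)+1$.
Define
\[ \theta_t(f)=\bigl(e^{-t}n(f),(e^{t_j-t},q_j^+,q_j^-)_j\bigr)\in
\R\times\prod_j\bigl([0,\infty)\times Q(o_j)^2\bigr). \]
By the exact sequence and Theorem \ref{thm:abem}, the measures
$e^{-(h-1)t}\sum_{f\in H}\delta_{\theta_t(f)}$ converge vaguely to
\[ \omega=ds_0\times\prod_j\bigl(h_{Y_j}s_j^{h_{Y_j}-1}ds_j\times\nu_j\bigr), \]
where $\nu_j$ is the limit measure in Theorem \ref{thm:abem}. For
$\omega$-almost every $\theta=(s_0,(s_j,q_j^+,q_j^-)_j)$, formula
\eqref{eq:regular}, with $\beta^\pm=\beta$ and with $|s_0|$ in place of
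$s_0$, defines a map $A_\theta$ whose coefficients and foliations
satisfy the conditions for regularity.

\begin{claim}\label{claim:continuity}
For such $\theta$, if $t\to\infty$ and $\theta_t(f)\to\theta$ along a
sequence, then $e^{-t}f\to A_\theta$.
\end{claim}

\begin{proof}
Let $L=\max\{e^t,\|f\|\}$. Pass to any subsequence on which
$e^t/L\to u$, $f/L\to A$ and $f^{-1}/L\to A^*$. By \eqref{eq:flow}, with
the limiting foliations,
\[ i(A\lambda,\beta)=i(A\lambda,F_j^+)=0,\qquad
i(A\lambda,E_j^+)=us_j\,i(\lambda,F_j^-). \]
As $F_j^+$ fills $Y_j$ and is uniquely ergodic, and $i(F_j^+,E_j^+)=1$,
this gives
\[ A\lambda=a(\lambda)\beta+u\sum_js_j\,i(\lambda,F_j^-)F_j^+ \]
for some function $a$. The same holds for $A^*$, with the signs
exchanged and a function $a^*$. The identity
$i(A\lambda,\mu)=i(\lambda,A^*\mu)$ reduces to
$a(\lambda)i(\beta,\mu)=i(\lambda,\beta)a^*(\mu)$, so $a$ is a multiple
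of $i(\cdot,\beta)$. Evaluating $|\operatorname{tw}|$ on $Ac$ shows that
the multiple is $u|s_0|$. Thus $A=uA_\theta$. If $u=0$, then $L=\|f\|$
eventually and $\|A\|=1$, which is absurd. So $u>0$, and
$e^{-t}f\to A_\theta$.
\end{proof}

By homogeneity, $|n(f)|\le C\|f\|$. Kerckhoff's formula in $Y_j$ gives
$e^{t_j}\le C\|f\|$, as extremal lengths at $o_j$ and at $x$ are
comparable on $\MF(Y_j)$. So a bound on $\|e^{-t}f\|$ confines
$\theta_t(f)$ to a compact set. By Claim \ref{claim:continuity} and the
extended continuous mapping theorem, the measures
$e^{-(h-1)t}\sum_{f\in H}\delta_{e^{-t}f}$ converge vaguely, on the cone
over $\PP$, to the image of $\omega$ under $\theta\mapsto A_\theta$.

The letters of our type form a finite union of cosets $Hw$. Composition
with $w$ is a homeomorphism of the cone, and $A_\theta w$ has the form
\eqref{eq:regular} for this type. So we also obtain a limit measure for
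the letters. It is non-zero, locally finite and homogeneous of degree
$h-1$, so it gives no mass to $0$ or to $\{\|A\|=1\}$. Restrict it to
$\{\|A\|\le1\}$ and project to $\PP$ to obtain $\rho$. The last
assertion follows from the absolute continuity of the $\nu_j$.
\end{proof}

A \emph{word} of length $k+1$ is a sequence of letters
$(f_i,\beta_i^\pm)$, $0\le i\le k$, with $\beta_{i-1}^-\ne\beta_i^+$ for
$1\le i\le k$. Its \emph{product} is $\gamma=f_0\cdots f_k$. Extend the
sequence periodically, and set
\[ p_0=1,\qquad p_{i+1}=p_if_i,\qquad z_i=p_ix,\qquad
\alpha_i=p_i\beta_i^+=p_{i+1}\beta_i^-. \]
Suppose a second word $(f_i')$ has the same sequence of types. Then
$\theta_i=p_if_i'f_i^{-1}p_i^{-1}$ preserves $\alpha_i$ and its sides,
and
\begin{equation}\label{eq:theta}
p'_{i+1}=\theta_0\cdots\theta_i\,p_{i+1}.
\end{equation}
The group $\G^k$ acts freely on words, preserving the product. The
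element $(u_1,\dots,u_k)$ replaces $f_i$ by $u_i^{-1}f_iu_{i+1}$ and
$\beta_i^+$ by $u_i^{-1}\beta_i^+$, where $u_0=u_{k+1}=1$. This extends
to a continuous action on $\LL^{k+1}$.

An ordered pair of regular points is \emph{compatible} if no foliation
$F_j^-$ of the first is proportional to a foliation $F^+_{j'}$ of the
second.

\begin{proposition}\label{prop:good}
Let $\KK\subset\LL^2$ be a compact set of compatible pairs. There is a
neighbourhood $U$ of $\KK$, and a finite set $\Phi\subset\G$, with the
following properties. Call a word of any length \emph{good} if all its
cyclically consecutive pairs of letters lie in $U$.
\begin{enumerate}
\item For a good word, the $z_i$ and $\alpha_i$ form a $\gamma$-periodic
chain.
\item Good words with the same sequence of types have products with the
same translation length.
\item If two good words of length $k+1$ have the same product $\gamma$,
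and $k\ge k(\lfloor\tau_\gamma\rfloor)$, then they differ by an element
of $\Phi^k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Only finitely many types are involved. By compactness, to show that a
quantity is bounded, or large, for small $U$, it suffices to consider
sequences of pairs of letters converging to a point of $\KK$.

Suppose letters $f_n$ converge to a regular point. For a curve $c$ in
$Y_j^-$, the curves $f_nc$ converge projectively to $F_j^+$, and
$d_{Y_j^+}(f_nc,f_nx)$ is constant. By (P7), the projection of $f_nx$ to
$Y_j^+$ converges to the boundary point given by $F_j^+$. The identity
$i(f^{-1}\lambda,\mu)=i(\lambda,f\mu)$ shows that $f_n^{-1}/\|f_n\|$
converges to \eqref{eq:regular} with the signs exchanged. So the
projection of $f_n^{-1}x$ to $Y_j^-$ converges to the point given by
$F_j^-$.

(1) Let $(f_n,f_n')$ converge to a point of $\KK$. Let $\beta$ be the
curve $\beta^-$ of the first letter, and $\beta'$ the curve $\beta^+$ of
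the second. We show that $(f_n^{-1}x|f_n'x)_x$ is bounded in each side
of $\beta$ and of $\beta'$. If $\beta=\beta'$, then the two sequences
converge to distinct boundary points, by compatibility. Otherwise
$\beta$ cuts a side $Y'$ of $\beta'$. For some $n_0$ and all $n\ge n_0$,
the shadow of $[f'_{n_0}x,f'_nx]$ in $Y'$ is far from $\pi_{Y'}(\beta)$,
so $\beta$ is nowhere short on this segment. By (P2), $d_Y(x,f_n'x)$ is
bounded for each side $Y$ of $\beta$. The sides of $\beta'$ are
symmetric.

So for small $U$ the Gromov products in $\Delta_Y(i)$ are bounded by a
constant depending only on $\KK$. Shrinking $U$ makes all the
$d_Y(z_i,z_{i+1})$, and hence all the $\Delta_Y(i)$, as large as we
wish.

(2) If $k=0$ and $\beta_0^-=\beta_0^+$, then both products fix a curve.
Otherwise the labels $\alpha_i$ are not all equal. By Proposition
\ref{prop:chain} and Lemma \ref{lem:thread}, the curves $\alpha_i$ with
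$0\le i<N(k+1)$, with repetitions deleted, are threaded on a geodesic
from $\gamma^{-L}c$ to $\gamma^{N+L}c$, where $L$ is independent of $N$.
If $\gamma'$ is the other product, then Lemma \ref{lem:transport} and
\eqref{eq:theta} give
\[ d_\CC(\gamma^{-L}c,(\gamma')^N\gamma^Lc)\le\tau_\gamma N+o(N). \]
So $\tau_{\gamma'}\le\tau_\gamma$, and equality follows by symmetry.

(3) We use primes for the second word. The curves $\alpha_0$ and
$\alpha_0'$ lie in a fixed finite set. By Lemma \ref{lem:local},
$d_Y(x,\gamma x)$ is as large as we wish in all their sides. If they
were distinct, this would contradict (P4) for $z=\gamma x$. So
$\alpha_0=\alpha_0'$, which settles the case $k=0$.

If $k\ge1$, then Proposition \ref{prop:chain} gives principal curves
$\alpha_0\prec\dots\prec\alpha_k\preceq\gamma\alpha_0$. By Proposition
\ref{prop:principal}, there are at most $k+1$ principal curves between
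$\alpha_0$ and $\gamma\alpha_0$ inclusive. Hence $\alpha_i=\alpha_i'$
for all $i$, and the words differ by the elements $u_i=p_i^{-1}p_i'$. By
(P5), it remains to bound $d_W(z_i,z_i')$ for $1\le i\le k$, uniformly
in the subsurface $W$.

The curves $\alpha_{i-1}$ and $\alpha_i$ are carried into a fixed finite
set by both $p_i^{-1}$ and $(p_i')^{-1}$. So if either cuts $W$, the
bound follows from (P5). If neither does, then $W$ is a proper
subsurface of a side $Y$ of one of them, which is cut by the other. Say
$Y$ is a side of $\alpha_i$. We bound $d_W(z_i,\gamma x)$, and the same
argument bounds $d_W(z_i',\gamma x)$. If $Y$ is a side of
$\alpha_{i-1}$, use $x$ in place of $\gamma x$.

Suppose there is no bound, however small $U$ is. Translate a sequence of
counterexamples by $p_i^{-1}$, and pass to a subsequence. We obtain a
fixed side $Y$, cut by a fixed curve $\beta$, letters $f_n$ converging
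to a regular point, points $y_n$, and subsurfaces $W_n\subsetneq Y$ not
cut by $\beta$, with $d_{W_n}(x,y_n)\to\infty$. By Lemma
\ref{lem:local}, $(x|y_n)_{f_nx}$ is bounded in $Y$. So $\pi_Y(y_n)$
converges to the same boundary point as $\pi_Y(f_nx)$. Every curve of
$Y$ which does not cut $W_n$ is within $O(1)$ of $\pi_Y(\beta)$. By
(P3), there is an $n_0$ with $d_{W_n}(y_{n_0},y_n)=O(1)$ for $n\ge n_0$.
As $d_{W_n}(x,y_{n_0})$ is bounded by (P5), this is a contradiction.
\end{proof}

\section{Asymptotics}\label{sec:asymptotics}

We first complete the proof of the uniform estimate.

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
By Proposition \ref{prop:upper}, only the lower bound remains, and we
may take $y=x$. Let $n=\lfloor B\rfloor$. Take the path $c_0,\dots,c_n$
and the curves $\alpha_0,\dots,\alpha_k$ of Lemma \ref{lem:realize}.
There are finitely many orbits of curves, and of pairs of disjoint
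curves. So we may assume that $c_0$ lies in a fixed finite set, and
choose $p_1,\dots,p_k$ so that the pairs
$p_i^{-1}(\alpha_{i-1},\alpha_i)$ do too. Put $p_0=1$, and choose
$p_{k+1}$ with $p_{k+1}c_0=c_n$. This defines a word whose types lie in
a finite set independent of $n$. By Lemma \ref{lem:transport} and
\eqref{eq:theta}, the product $\gamma$ of any word with the same
sequence of types satisfies
$\tau_\gamma\le d_\CC(c_0,\gamma c_0)\le n$.

For each type in this finite set, choose a regular point in the support
of $\rho$. By Proposition \ref{prop:equi}, for almost every choice all
ordered pairs of these points are compatible, including a point with
itself. Apply Proposition \ref{prop:good} to this set of pairs. Choose
neighbourhoods of the points, with $\rho$-null boundaries, so small that
all words formed from their letters are good. By Proposition
\ref{prop:equi}, there are $c>0$ and an integer $t_0\ge1$ such that, for
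$t\ge t_0$, each neighbourhood contains at least $ce^{(h-1)t}$ letters
with $t-1<|f|\le t$.

Sum over the ways of writing $\lfloor r\rfloor$ as an ordered sum of
$k+1$ integers, each at least $t_0$. By the triangle inequality and
Proposition \ref{prop:good}(3),
\[ N_B(r)\ge\frac{c^{k+1}}{|\Phi|^k}
\binom{\lfloor r\rfloor-(k+1)t_0+k}{k}e^{(h-1)\lfloor r\rfloor} \]
for $r\ge2(k+1)t_0+2$. The binomial coefficient is then at least
$C^{-B-1}(1+r/(B+1))^k$, as required. For $2t_0+2\le r<2(k+1)t_0+2$, we
have $(1+r/(B+1))^k\le C^{B+1}$, and the bound follows from
$N_B(r)\ge N_0(r)$.
\end{proof}

Now fix $B$, and let $k=k(\lfloor B\rfloor)$. Let $X\subset\LL^{k+1}$ be
the open and closed set on which $\beta_{i-1}^-\ne\beta_i^+$ for
$1\le i\le k$, and let $\mu$ be the product of the measures $\rho$ on
$X$. A word $w$ of length $k+1$ determines a point $\bar w\in X$, and we
write $|w|=\sum|f_i|$.

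\begin{lemma}\label{lem:convolution}
Let $\psi\ge0$ be a continuous function on $X$ with compact support, and
let $\delta$ be continuous near its support. Then
\[ \lim_{r\to\infty}\frac1{r^ke^{(h-1)r}}\sum_{|w|+\delta(\bar w)\le r}\psi(\bar w)
=\frac{(h-1)^k}{k!}\int_X\psi\,e^{-(h-1)\delta}\,d\mu. \]
\end{lemma}

\begin{proof}
Let $V$ be a subset of one copy of $\PP$, with $\rho$-null boundary. By
Proposition \ref{prop:equi}, there are $(\rho(V)+o(1))e^{(h-1)t}$
letters in $V$ with $|f|\le t$. By partial summation, the sum of
$e^{-(h-1)|f|}$ over these letters is $((h-1)\rho(V)+o(1))t$. So for
$m\ge1$,
\[ \sum_{f\text{ in }V,\ |f|\le r}(r-|f|)^{m-1}e^{(h-1)(r-|f|)}
=\Bigl(\frac{(h-1)\rho(V)}m+o(1)\Bigr)r^me^{(h-1)r}. \]
By induction on the number of letters, the formula holds when $\psi$ is
the characteristic function of a product of such sets and $\delta$ is
constant. In general, partition the support into small products, and
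approximate $\psi$ and $\delta$ from above and below.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Call a point of $X$ \emph{generic} if its coordinates are regular, and
its cyclically consecutive pairs are compatible. By Proposition
\ref{prop:equi}, almost every point is generic. Define
\[ \delta(A_0,\dots,A_k)=\log\sup_{\lambda\ne0}\|A_0\cdots A_k\lambda\|_x/\|\lambda\|_y. \]
This is a continuous function to $[-\infty,\infty)$. By
\eqref{eq:kerckhoff}, the product $\gamma$ of a word $w$ satisfies
$d(x,\gamma y)=|w|+\delta(\bar w)$.

\begin{claim}
The function $\delta$ is finite at generic points.
\end{claim}

\begin{proof}
If $A_{i-1}\lambda=0$, then $\lambda$ has zero intersection number with
all the foliations $F_j^-$ of $A_{i-1}$, so it is a combination of these
and $\beta_{i-1}^-$. Every foliation in the image of $A_i$ is a
combination of $\beta_i^+$ and foliations filling sides of $\beta_i^+$.
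As $\beta_{i-1}^-\ne\beta_i^+$, and a side determines its curve, only
the zero foliation has both forms. So $A_0\cdots A_k\ne0$.
\end{proof}

Fix $\eta>0$, and take $R$ from Proposition \ref{prop:upper}. Let $X_R$
be the compact open subset of $X$ on which all the curves $\beta_i^\pm$
have length at most $R$ at $x$. Choose a compact set $Z\subset X_R$ of
generic points with $\mu(X_R\setminus Z)\le\eta e^{-(h-1)R}$. Apply
Proposition \ref{prop:good} to the cyclically consecutive pairs of
coordinates of points of $Z$. Choose a continuous function
$\phi_0\colon X\to[0,1]$, equal to one near $Z$, whose support lies in
$X_R$, contains only good words, and contains only points where $\delta$
is finite.

Apply Lemma \ref{lem:convolution} to a continuous function
$X_R\to[0,1]$ which vanishes on $Z$ and equals one where $\phi_0<1$. For
large $r$, at most $C\eta r^ke^{(h-1)r}$ words in $X_R$ have $\phi_0<1$
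and $|w|\le r+d(x,y)+R$. Here and below, $C$ is independent of $\eta$.
So by Proposition \ref{prop:upper},
\begin{equation}\label{eq:most}
\begin{gathered}
\text{all but $C\eta r^ke^{(h-1)r}$ of the elements counted by $N_B(r)$}\\
\text{are products of words with $\phi_0=1$.}
\end{gathered}
\end{equation}

By Proposition \ref{prop:good}(2), the translation length of the product
of a good word depends only on its sequence of types. Let $\phi$ equal
$\phi_0$ for the sequences of types for which this length is at most
$B$, and zero for the others. Set
\[ \psi(\xi)=\frac{\phi(\xi)}{\max\bigl\{1,\sum_{u\in\Phi^k}\phi(u\xi)\bigr\}}. \]
This function is continuous, with compact support. Suppose $w$ has
product $\gamma$ and $\phi(\bar w)>0$. Then $\tau_\gamma\le B$, so by
Proposition \ref{prop:good}(3) and the freeness of the action, the sum
in the denominator at $\bar w$ is the sum of $\phi$ over all words with
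product $\gamma$. Consequently the sum of $\psi$ over the words with a
given product $\gamma$ is at most one. It is zero if $\tau_\gamma>B$. It
is one if $\tau_\gamma\le B$ and one of these words has $\phi_0=1$. By
\eqref{eq:most}, for large $r$,
\[ 0\le N_B(r)-\sum_{|w|+\delta(\bar w)\le r}\psi(\bar w)\le C\eta r^ke^{(h-1)r}. \]
By Lemma \ref{lem:convolution}, the upper and lower limits of
$N_B(r)/r^ke^{(h-1)r}$ differ by at most $C\eta$. As $\eta$ is
arbitrary, the limit exists. It is finite and positive by Theorem
\ref{thm:uniform}.

Finally, let $g\ge2$ and $n=\lfloor B\rfloor$. By \eqref{eq:most}, it
suffices to show that if $\gamma$ is the product of a good word of
length $k+1$, and $\tau_\gamma\le B$, then $\tau_\gamma=n$. If $n=0$,
then the labels of its chain are all equal, by Propositions
\ref{prop:principal} and \ref{prop:chain}, so $\gamma$ fixes a curve. If
$n\ge1$, then $\gamma$ has at least $k$ orbits of principal curves, and
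$k\ge2n>\tau_\gamma$. By Proposition \ref{prop:principal},
$\tau_\gamma$ is an integer with $k(\tau_\gamma)\ge k(n)$, and so
$\tau_\gamma=n$.
\end{proof}

\end{document}
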